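\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\IP}{IP}

\newcommand{\KK}{{\mathbb K}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\pp}{{\mathfrak p}}

\begin{document}

\title{Initial ideals of normal edge rings of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n \ge 65$, we construct a graph on $n$ vertices whose edge ring is normal, but whose toric ideal has an embedded prime in each of its initial ideals. This gives a negative answer to Sturmfels' question of whether a normal toric ideal always has a Cohen--Macaulay initial ideal, and to a question of Ho\c{s}ten and Thomas on Gomory families of integer programs. The unavoidable loss of depth grows linearly with $n$. The argument also shows that the edge polytopes of these graphs have no unimodular triangulation, regular or not.
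\end{abstract}

\maketitle

\section{Introduction} \label{sec.intro}

This paper is about the initial ideals of normal toric ideals. Let $A$ be a finite set of lattice vectors lying in an open half-space. Let $S$ be the polynomial ring over a field $\KK$ with one variable for each element of $A$, and let $I_A \subseteq S$ be the toric ideal of $A$. The configuration $A$ is \emph{normal} if
$$\NN A = \ZZ A \cap \RR_{\ge 0} A.$$
In this case $S/I_A$ is Cohen--Macaulay, by a theorem of Hochster \cite{Ho}.

Two questions ask how much of this survives a well-chosen Gr\"obner degeneration. Suppose that $A$ is normal.
\begin{enumerate}
\item (Sturmfels; see \cite{OT}.) Is there a monomial order $<$ on $S$ for which $S/\ini_<(I_A)$ is Cohen--Macaulay?
\item (Ho\c{s}ten and Thomas \cite{HT}.) Is there at least a monomial order $<$ for which $\ini_<(I_A)$ has no embedded primes?
\end{enumerate}
The second question comes from integer programming. In that language, it asks for a generic cost vector for which every integer program with matrix $A$ is solved by one of its Gomory relaxations.

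Both answers are positive when $A$ has a regular unimodular triangulation \cite[Chapter 8]{St}. They remain positive for the larger class of $\Delta$-normal configurations, by \cite{OT} for (1) and \cite{HT} for (2). Some normal configurations have no regular unimodular triangulation \cite{OH99}, or even no unimodular cover \cite{BG}, but this only rules out squarefree initial ideals. Hibi, Higashitani, Kimura and O'Keefe \cite{HHKO14} found normal edge rings of arbitrary dimension with an initial ideal of depth six; in their examples, a different order gives a Cohen--Macaulay initial ideal. As far as we know, both questions have remained open.

We answer them in the negative, using edge rings of graphs. The method has a parallel in the work of Gu, H\`a, O'Rourke and Skelton \cite{GHOS} on symbolic powers of the edge ideal $I$ of a unicyclic graph. Let $C$ be the cycle, of length $2r+1$, and let $w_C$ be the product of its vertices. They show that this one monomial accounts for the whole difference between symbolic and ordinary powers \cite[Theorem 3.4]{GHOS}. They also compute $I^{r+1} : w_C$, from the fact that $x_vw_C$ factors into edges whenever $v$ lies on or next to $C$ \cite[Lemma 5.6 and Proposition 5.9]{GHOS}. Thus $w_C$ witnesses an embedded prime, and the vertices dominated by $C$ lie in that prime. A similar mechanism appears in our initial ideals. The witness is a factorization of $w_Cw_{C'}$ for two odd cycles, and the dominated vertices correspond to vertices adjacent to both cycles.

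For an initial ideal, the outcome at a given pair of cycles depends on the order. Our first result gives a condition under which every order fails at some pair. A \emph{tip} on an edge is a vertex whose only neighbors are the two ends of that edge. A \emph{twisted chain} is a sequence of directed induced $5$-cycles, in which consecutive cycles share two consecutive directed edges, and the last cycle is the reverse of the first. The result applies to all \emph{$G$-graded} monomial ideals, that is, those with the same multigraded Hilbert function as the toric ideal $I_G$. Every initial ideal of $I_G$ is one of them.

\medskip
\noindent{\bf Theorem \ref{thm.embedded}.} Let $G$ be a connected graph on $n$ vertices. Suppose that $G$ contains a twisted chain of length $\ell$, and that each edge of the chain has at least $k \ge 1$ tips. Then every $G$-graded monomial ideal has an embedded prime $\pp$ with $\dim S/\pp \le n - k/(5\ell)$.
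\medskip

The proof shows that an ideal without embedded primes would single out a direction on each $5$-cycle, consistently along the chain. A twisted chain admits no such choice.

It then remains to reconcile a twisted chain with normality. We do so by moving a $5$-cycle once around a Klein bottle, in a graph with no induced $4$-cycle, and passing to the complementary graph. This leads to our main result.

\medskip
\noindent{\bf Theorem \ref{thm.main}.} For every $n \ge 65$, there is a connected graph $G$ with $n$ vertices and $2n+170$ edges such that, over every field, the following hold.
\begin{enumerate}
\item The edge ring $\KK[G]$ is normal of dimension $n$.
\item Every $G$-graded monomial ideal $J$, and in particular every initial ideal of $I_G$, has an embedded prime, and
$$\depth S/J \le n - \frac{n-64}{3000}.$$
\end{enumerate}
\medskip

The smallest of these graphs has $65$ vertices and $300$ edges. Because the theorem is not limited to initial ideals, it also shows that the edge polytope of $G$ has no unimodular triangulation at all (Corollary \ref{cor.triangulation}). By contrast, every normal edge polytope has a unimodular cover \cite{OH98}, and the example of \cite{OH99} has a non-regular unimodular triangulation \cite{FZ}.

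Some ingredients of the construction have appeared before. The graph of Ohsugi and Hibi \cite{OH99} is a single $5$-cycle with one tip on each edge, and our graphs are assembled from copies of it. Two triangles joined by many paths of length two were used in \cite{HHKO11} to produce edge rings of small depth. The complement of a triangulated surface with no induced $4$-cycle was used for a different purpose by Nevo and Peeva \cite{NP}.

Section \ref{sec.prel} fixes terminology and recalls the facts that we need. In Section \ref{sec.colon}, we study colon ideals attached to pairs of triangles and prove Theorem \ref{thm.embedded}. Section \ref{sec.graph} contains the construction and the proof of Theorem \ref{thm.main}. The consequences for integer programs and triangulations are drawn in Section \ref{sec.app}.

\section{Preliminaries} \label{sec.prel}

We begin with the graph-theoretic notions, and then turn to edge rings.

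\medskip
\noindent{\bf Graph Theory.} All graphs are simple, and they are finite except for one auxiliary graph in Section \ref{sec.graph}. We write $ab$ for the edge joining $a$ and $b$.

\begin{definition} Let $G$ be a graph.
\begin{enumerate}
\item $G$ is \emph{gap-free} if any two disjoint edges of $G$ are joined by an edge. Equivalently, the complement of $G$ has no induced $4$-cycle.
\item A \emph{tip} on an edge $ab$ is a vertex whose neighborhood is exactly $\{a,b\}$.
\item A \emph{pentagon} is an induced $5$-cycle of $G$, together with one of its two cyclic directions.
\end{enumerate}
\end{definition}

\begin{definition} A \emph{twisted chain} of length $\ell$ in $G$ is a sequence of pentagons $P_0, \dots, P_\ell$ such that
\begin{enumerate}
\item for $1 \le j \le \ell$, the pentagons $P_{j-1}$ and $P_j$ contain a common directed path $a \to b \to c$; and
\item $P_\ell$ is $P_0$ with its direction reversed.
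\end{enumerate}
The \emph{edges of the chain} are the edges of $G$ that lie on some $P_j$.
\end{definition}

\noindent{\bf Edge Rings and Their Degenerations.} Let $G$ be a connected non-bipartite graph with vertex set $V$ and edge set $E$, and let $n = |V|$. For $e \in E$, let $\rho(e) \in \ZZ^V$ be the sum of the unit vectors at the two ends of $e$. These vectors span $\RR^V$. Let $Q$ be the monoid that they generate, and for $\sigma \subseteq E$ let $\cone(\sigma)$ be the real cone spanned by $\{\rho(e) \mid e \in \sigma\}$.

Let $S = \KK[y_e \mid e \in E]$, graded by $\deg y_e = \rho(e)$.

\begin{definition} The \emph{edge ring} $\KK[G]$ and the \emph{toric ideal} $I_G$ are the image and the kernel of the map
$$S \longrightarrow \KK[x_v \mid v \in V], \qquad y_{ab} \mapsto x_ax_b.$$
A \emph{factorization} of a monomial $x^\alpha$ is a monomial of $S$ that maps to $x^\alpha$.
\end{definition}

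The ring $\KK[G]$ has dimension $n$. Its normality is decided by the following theorem of Ohsugi and Hibi \cite[Corollary 2.3]{OH98} and Simis, Vasconcelos and Villarreal \cite{SVV}.

\begin{theorem} \label{thm.normal}
The edge ring of a connected graph is normal if and only if any two vertex-disjoint odd cycles of the graph are joined by an edge.
\end{theorem}

\begin{definition} A monomial ideal $J \subseteq S$ is \emph{$G$-graded} if, for every $\alpha \in Q$, exactly one factorization of $x^\alpha$ lies outside $J$.
\end{definition}

These are the monomial $A$-graded ideals of \cite[Chapter 10]{St}, for $A = \{\rho(e) \mid e \in E\}$. The monomials outside an initial ideal of $I_G$ form a basis of $\KK[G]$, so every initial ideal is $G$-graded.

For a monomial ideal $J$, let $\Delta(J)$ be the simplicial complex of those $\sigma \subseteq E$ for which $J$ contains no monomial in the variables $y_e$, $e \in \sigma$. The monomial primes containing $J$ are the ideals
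$$\pp_\sigma = (y_e \mid e \notin \sigma), \qquad \sigma \in \Delta(J),$$
and $\dim S/\pp_\sigma = |\sigma|$. The next lemma is known (see \cite[Theorem 10.10]{St}); we include a short proof.

\begin{lemma} \label{lem.pure}
Let $J$ be a $G$-graded monomial ideal.
\begin{enumerate}
\item For $\sigma \in \Delta(J)$, the vectors $\rho(e)$, $e \in \sigma$, are linearly independent.
\item Every minimal prime $\pp$ of $J$ satisfies $\dim S/\pp = n$.
\end{enumerate}
\end{lemma}

\begin{proof} (1) A linear dependence can be chosen with integer coefficients. Its positive and negative parts would give two distinct monomials of the same degree, both outside $J$.

(2) Let $N$ be an upper bound for the exponents in the minimal generators of $J$. If $y^v \notin J$, then $\{e \mid v_e \ge N\} \in \Delta(J)$. Hence every point of $Q$ is within a fixed distance of the closed set
$$Z = \bigcup_{\sigma \in \Delta(J)} \cone(\sigma).$$
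Applying this to large multiples of a point and rescaling, we get $Q \subseteq Z$, and therefore $Z = \cone(E)$. Since $\cone(E)$ is the closure of its interior, it is already covered by the cones with $|\sigma| = n$.

Now let $\tau \in \Delta(J)$. Then $\sum_{e \in \tau}\rho(e)$ is a nonnegative rational combination of the vectors $\rho(e)$, $e \in \sigma$, for some $\sigma \in \Delta(J)$ with $|\sigma| = n$. Clearing denominators gives two monomials of the same degree outside $J$, one with support $\tau$ and the other with support contained in $\sigma$. They must be equal, so $\tau \subseteq \sigma$. Thus all facets of $\Delta(J)$ have $n$ elements.
\end{proof}

\section{Colon ideals of pairs of odd cycles} \label{sec.colon}

Our goal here is to show that a twisted chain with tips forces an embedded prime. Normality plays no role in this section. Throughout, $G$ is a connected non-bipartite graph and $J \subseteq S$ is a $G$-graded monomial ideal.

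For a triangle with vertices $a,b,p$, let $w_{abp} = x_ax_bx_p$. This monomial has no factorization. As in \cite{GHOS}, it acquires one when it is multiplied by a vertex on or next to the triangle:
$$x_bw_{abp} = (x_ax_b)(x_bx_p), \qquad x_cw_{abp} = (x_ax_p)(x_bx_c) \quad \text{if } bc \in E.$$
Applied to two triangles at once, these identities give the following factorizations.

\begin{lemma} \label{lem.factor}
\
\begin{enumerate}
\item Let $a,b,c$ be an induced path, and let $p$ and $m$ be tips on $ab$ and $bc$, respectively. Then $w_{abp}w_{bcm}$ has exactly two factorizations, namely
$$y_{ap}y_{bc}y_{bm} \quad \text{and} \quad y_{cm}y_{ab}y_{bp}.$$
\item Let $a,b,c,d$ be an induced path, and let $p$ and $q$ be tips on $ab$ and $cd$, respectively. Then $w_{abp}w_{cdq}$ has exactly one factorization, namely $y_{ap}y_{bc}y_{dq}$.
\end{enumerate}
\end{lemma}

\begin{proof} (1) The vertices $a,p,b,c,m$ induce two triangles that meet in $b$. In a factorization, $a$ and $p$ are either paired with each other or both paired with $b$. The same is true of $c$ and $m$. Since $x_b$ has exponent two, exactly one of these two pairs uses $b$.

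(2) The vertices $a,p,b,c,d,q$ induce two disjoint triangles together with the edge $bc$. A factorization is a perfect matching of this graph. It must contain $bc$, because each triangle has an odd number of vertices. The other two edges are then forced.
\end{proof}

Exactly one of the two monomials in Lemma \ref{lem.factor}(1) belongs to $J$. We record which one, in terms borrowed from the theory of stable matchings.

\begin{definition} \label{def.prefer}
\
\begin{enumerate}
\item Let $a,b,c$ be an induced path with tips $p$ on $ab$ and $m$ on $bc$. We say that $b$ \emph{prefers $m$ to $p$} if $y_{ap}y_{bc}y_{bm} \in J$.
\item Let $a,b,c,d$ be an induced path with tips $p,m,q$ on $ab, bc, cd$, respectively. The triple $(p,m,q)$ is \emph{blocking} if $b$ prefers $m$ to $p$, and $c$ prefers $m$ to $q$.
\end{enumerate}
\end{definition}

In the situation of (1), either $b$ prefers $m$ to $p$ or $b$ prefers $p$ to $m$, and not both. The next lemma is our counterpart of the colon computations in \cite[Section 5]{GHOS}.

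\begin{lemma} \label{lem.colon}
Let $(p,m,q)$ be a blocking triple on the induced path $a,b,c,d$, and let $u = y_{ap}y_{bc}y_{dq}$. Then $u \notin J$, and $y_e \in J:u$ for every edge $e$ containing $m$.
\end{lemma}

\begin{proof} By Lemma \ref{lem.factor}(2), $u$ is the only monomial of its degree, so $u \notin J$. The edges containing $m$ are $bm$ and $cm$. The two preferences say that $J$ contains $y_{ap}y_{bc}y_{bm}$ and $y_{dq}y_{bc}y_{cm}$. The first of these divides $y_{bm}u$, and the second divides $y_{cm}u$.
\end{proof}

\begin{example} \label{ex.local}
Fix an induced path $a,b,c,d$ with tips $p,m,q$. If $J$ is the initial ideal for a lexicographic order in which $y_{bc}$ is the largest variable, then $(p,m,q)$ is blocking. If $J$ is the initial ideal for a reverse lexicographic order in which $y_{bc}$ is the smallest variable, then it is not. So a single triple can always be avoided by a suitable order.
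\end{example}

On a twisted chain, the triples cannot all be avoided at once.

\begin{lemma} \label{lem.blocking}
Let $P_0, \dots, P_\ell$ be a twisted chain in $G$, and suppose that one tip has been selected on each edge of the chain. Then one of $P_0, \dots, P_{\ell-1}$ contains a path on four vertices whose three selected tips form a blocking triple.
\end{lemma}

\begin{proof} Paths on three or four vertices of a pentagon are induced, so Definition \ref{def.prefer} applies to them. Let $a \to b \to c$ be a directed path of $P_j$. Call $b$ \emph{forward} on $P_j$ if it prefers the selected tip on $bc$ to the selected tip on $ab$. Otherwise, call $b$ \emph{backward} on $P_j$.

Suppose that some $P_j$ has vertices of both kinds. Going around $P_j$, we find a directed edge $b \to c$ with $b$ forward and $c$ backward. Extend it to a path $a \to b \to c \to d$ of $P_j$. Both $b$ and $c$ prefer the tip on $bc$, so the selected tips on this path form a blocking triple. Since $P_\ell$ and $P_0$ have the same underlying cycle, we may take $j < \ell$, and the assertion holds.

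Suppose instead that, on each $P_j$, all five vertices are of the same kind. The pentagons $P_{j-1}$ and $P_j$ share a directed path $a \to b \to c$, and the kind of $b$ depends only on this directed path. Hence $P_{j-1}$ and $P_j$ are of the same kind. It follows that $P_0$ and $P_\ell$ are of the same kind. This is impossible, because reversing a pentagon exchanges its forward and backward vertices.
\end{proof}

We can now prove the first result stated in the introduction, together with the form of the witness.

\begin{theorem} \label{thm.embedded}
Let $G$ be a connected graph on $n$ vertices. Suppose that $G$ contains a twisted chain of length $\ell$, and that each edge of the chain has at least $k \ge 1$ tips. Let $J$ be a $G$-graded monomial ideal.
\begin{enumerate}
\item There are a monomial $u \notin J$, whose edges form a matching of size three, and a set $M$ of at least $k/(5\ell)$ vertices, such that $y_e \in J:u$ for every edge $e$ that meets $M$.
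\item $J$ has an embedded prime $\pp$ with $\dim S/\pp \le n - k/(5\ell)$.
\end{enumerate}
\end{theorem}

\begin{proof} (1) Fix exactly $k$ tips on each edge of the chain. Select one of them uniformly at random, independently for different edges. The pentagons $P_0, \dots, P_{\ell-1}$ contain at most $5\ell$ paths on four vertices. By Lemma \ref{lem.blocking}, every selection is blocking on at least one of these paths. Hence there is a path $a,b,c,d$ on which the selection is blocking with probability at least $1/(5\ell)$.

Thus at least $k^3/(5\ell)$ of the $k^3$ triples $(p,m,q)$ on this path are blocking. Consequently, there are tips $p$ on $ab$ and $q$ on $cd$ for which the set
$$M = \{m \mid (p,m,q) \text{ is blocking}\}$$
has at least $k/(5\ell)$ elements. The monomial $u = y_{ap}y_{bc}y_{dq}$ does not depend on $m$, so (1) follows from Lemma \ref{lem.colon}.

(2) The monomial ideal $J:u$ is proper. Let $\pp = \pp_\sigma$ be one of its minimal primes. Multiplication by $u$ embeds $S/(J:u)$ into $S/J$, so $\pp$ is an associated prime of $J$. In particular, $\sigma \in \Delta(J)$.

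By (1), no edge of $\sigma$ meets $M$. The vectors $\rho(e)$, $e \in \sigma$, therefore lie in a coordinate subspace of dimension $n - |M|$. They are linearly independent by Lemma \ref{lem.pure}(1), so
$$\dim S/\pp = |\sigma| \le n - |M| \le n - \frac{k}{5\ell} < n.$$
By Lemma \ref{lem.pure}(2), $\pp$ is not a minimal prime of $J$.
\end{proof}

\begin{example} \label{ex.OH}
One pentagon is not enough for this argument. Let $G$ be the graph of \cite{OH99}, consisting of a pentagon with one tip on each edge. For each directed edge $b \to c$ with tip $m$, give $y_{bm}$ weight one, and give all remaining variables weight zero. On a directed path $a \to b \to c$, the two monomials of Lemma \ref{lem.factor}(1) have weights two and zero, respectively. For any monomial order refining this weight, every vertex is forward, and there is no blocking triple on the pentagon.
\end{example}

\section{Twisted chains in gap-free graphs} \label{sec.graph}

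We now construct graphs that satisfy both the hypothesis of Theorem \ref{thm.embedded} and the normality criterion. The first lemma reduces this to finding a twisted chain in a gap-free graph.

\begin{lemma} \label{lem.tips}
Let $H$ be a connected gap-free graph. Let $G$ be obtained from $H$ by adding new vertices, each of which is a tip on an edge of $H$. Then $\KK[G]$ is normal.
\end{lemma}

\begin{proof} Every edge of $G$ outside $H$ joins a vertex of $H$ to a new vertex. These edges form a bipartite graph, so every odd cycle of $G$ contains an edge of $H$. Two vertex-disjoint odd cycles therefore contain two disjoint edges of $H$. Since $H$ is gap-free, these edges are joined by an edge, and Theorem \ref{thm.normal} applies.
\end{proof}

We shall describe $H$ through its complement. Let $T$ be the infinite graph with vertex set
$$\{(i,h) \mid i \in \{-2,-1,0,1,2\},\ h \in \ZZ,\ h \equiv i \pmod 2\}.$$
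We call $i$ the \emph{column} and $h$ the \emph{height} of $(i,h)$. Columns are arranged cyclically, so that sums and differences of columns are read modulo $5$. Two distinct vertices $(i,h)$ and $(i',h')$ are adjacent in $T$ when
\begin{align}
i - i' \equiv 0, \pm 1 \pmod 5 \quad \text{and} \quad |h-h'| \le 2. \label{eq.adjacent}
\end{align}
The map
$$\varphi(i,h) = (-i,\, h+10)$$
is an automorphism of $T$.

\begin{definition} Let $F$ be the graph whose vertices are the orbits of $\varphi$, where two orbits are adjacent if they have adjacent representatives in $T$. Let $H$ be the complement of $F$.
\end{definition}

\begin{lemma} \label{lem.gapfree}
The graph $H$ is connected and gap-free. It has $25$ vertices and $220$ edges.
\end{lemma}

\begin{proof} Each orbit has exactly one representative with $0 \le h \le 9$, so there are $25$ orbits. In $T$, a vertex has degree $7$ if its column is $\pm 2$, and degree $6$ otherwise. Its neighbors lie in distinct orbits, since their heights differ by at most $4$. Hence $F$ has $(10 \cdot 7 + 15 \cdot 6)/2 = 80$ edges, and $H$ has $300 - 80 = 220$ edges. Every vertex of $H$ has degree at least $17$, so $H$ is connected.

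Suppose that $F$ has an induced $4$-cycle, and lift it to a walk of length four in $T$. The two ends of this walk lie in the same orbit, and their heights differ by at most $8$, so they coincide. Nonadjacent orbits have nonadjacent representatives. We thus obtain an induced $4$-cycle in $T$. Let $\{v,v'\}$ and $\{z,z'\}$ be its two nonadjacent pairs, and write $h(\cdot)$ for the height.

If $h(v') \ge h(v)+3$, then $h(z)$ and $h(z')$ both lie in $[h(v')-2,\, h(v)+2]$, and so they differ by at most one. Hence the two pairs cannot both violate the second condition in (\ref{eq.adjacent}). We may therefore assume that $v$ and $v'$ violate the first condition. Their columns are then $i-1$ and $i+1$ for some $i$.

The only column within cyclic distance one of both $i-1$ and $i+1$ is $i$. So $z$ and $z'$ lie in column $i$. Being nonadjacent, they have heights that differ by at least $4$. Both heights are within $2$ of $h(v)$ and of $h(v')$. This forces
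$$h(v) = h(v') \quad \text{and} \quad \{h(z),h(z')\} = \{h(v)-2,\, h(v)+2\}.$$
The heights in the three consecutive columns $i-1,i,i+1$ then have the same parity. However, the parities in the five columns are even, odd, even, odd, even, and no three cyclically consecutive ones agree. This contradiction shows that $H$ is gap-free.
\end{proof}

\begin{lemma} \label{lem.chain}
The graph $H$ contains a twisted chain of length $15$ with at most $40$ edges.
\end{lemma}

\begin{proof} Let $(h_{-2},h_{-1},h_0,h_1,h_2)$ be integers with $h_i \equiv i \pmod 2$, any two of which differ by at most $2$. By (\ref{eq.adjacent}), the five vertices $(i,h_i)$ induce a $5$-cycle in $T$, in the order of their columns. A nonzero power of $\varphi$ changes heights by at least $10$, so their orbits induce a $5$-cycle in $F$. Hence they also induce a $5$-cycle in $H$, namely the complementary one. We direct it by $i \mapsto i+2$, so that it visits the columns in the order
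$$-2 \to 0 \to 2 \to -1 \to 1 \to -2.$$
Denote this pentagon by $P(h_{-2}, \dots, h_2)$.

Write $\mathbf 1 = (1,1,1,1,1)$, and set
\begin{align*}
P_{3t} &= P\big((0,1,0,1,0) + 2t\,\mathbf 1\big) && \text{for } 0 \le t \le 5, \\
P_{3t+1} &= P\big((2,1,2,1,0) + 2t\,\mathbf 1\big) && \text{for } 0 \le t \le 4, \\
P_{3t+2} &= P\big((2,1,2,1,2) + 2t\,\mathbf 1\big) && \text{for } 0 \le t \le 4.
\end{align*}
Consecutive pentagons are related as follows.
\begin{center}
\begin{tabular}{c|c|c}
step & columns that change & columns of a common directed path \\ \hline
$P_{3t}$ to $P_{3t+1}$ & $-2,\ 0$ & $2 \to -1 \to 1$ \\
$P_{3t+1}$ to $P_{3t+2}$ & $2$ & $-1 \to 1 \to -2$ \\
$P_{3t+2}$ to $P_{3t+3}$ & $-1,\ 1$ & $-2 \to 0 \to 2$
\end{tabular}
\end{center}

The heights of $P_0$ satisfy $h_i = h_{-i}$, and $(i,h_i+10) = \varphi(-i,h_{-i})$. Thus, in $H$, the vertex of $P_{15}$ in column $i$ is the vertex of $P_0$ in column $-i$. Under this identification, the direction $i \mapsto i+2$ becomes $i \mapsto i-2$. So $P_{15}$ is the reverse of $P_0$, and $P_0, \dots, P_{15}$ is a twisted chain.

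Finally, the three steps in the table replace $3$, $2$ and $3$ edges of the pentagon, respectively. The fifteen steps therefore introduce at most $40$ edges. These include the edges of $P_0$, because those are the edges of $P_{15}$ and every vertex is replaced during the last three steps.
\end{proof}

All the pieces of the main theorem are now in place.

\begin{theorem} \label{thm.main}
For every $n \ge 65$, there is a connected graph $G$ with $n$ vertices and $2n+170$ edges such that, over every field, the following hold.
\begin{enumerate}
\item The edge ring $\KK[G]$ is normal of dimension $n$.
\item Every $G$-graded monomial ideal $J$, and in particular every initial ideal of $I_G$, has an embedded prime, and
$$\depth S/J \le n - \frac{n-64}{3000}.$$
\end{enumerate}
\end{theorem}

\begin{proof} Let $k = \lfloor (n-25)/40 \rfloor$, so that $k \ge 1$ and $k \ge (n-64)/40$. Add $n-25$ new vertices to $H$ as tips on the edges of the chain in Lemma \ref{lem.chain}, placing at least $k$ on each of these edges. Call the resulting graph $G$. It is connected and non-bipartite, and it has $n$ vertices and $220 + 2(n-25) = 2n+170$ edges. Part (1) follows from Lemmas \ref{lem.tips} and \ref{lem.gapfree}.

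Since $H$ is an induced subgraph of $G$, the pentagons $P_0, \dots, P_{15}$ form a twisted chain in $G$. By Theorem \ref{thm.embedded}, $J$ has an embedded prime $\pp$ with
$$\dim S/\pp \le n - \frac{k}{75} \le n - \frac{n-64}{3000}.$$
The depth of $S/J$ is at most $\dim S/\pp$ for every associated prime $\pp$ of $J$ \cite[Proposition 1.2.13]{BH}, and (2) follows.
\end{proof}

\begin{corollary} \label{cor.questions}
Questions \textup{(1)} and \textup{(2)} of the introduction have negative answers over every field, even for normal configurations of $0/1$ vectors with two nonzero entries. Moreover, there are normal toric ideals $I_A$ for which
$$\min_{<}\ \big(\dim S/\ini_<(I_A) - \depth S/\ini_<(I_A)\big)$$
is arbitrarily large.
\end{corollary}

\begin{proof} Take $A = \{\rho(e) \mid e \in E\}$ for the graphs of Theorem \ref{thm.main}.
\end{proof}

\begin{remark} We have not tried to optimize the constants $65$ and $3000$. Sturmfels also asked whether a graded normal toric ideal $I_A$ has a Gr\"obner basis in degrees at most $\dim S/I_A$ (see \cite{OT}). Our examples do not settle that question.
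\end{remark}

\section{Integer programs and unimodular triangulations} \label{sec.app}

We close with two consequences of the construction. In this section, $G$ is any of the graphs constructed in the proof of Theorem \ref{thm.main}, and $A$ is its incidence matrix, with columns $\rho(e)$.

For a cost vector $\omega \in \RR^E$ and for $\alpha \in Q$, consider the integer program
$$\IP_\omega(\alpha): \qquad \text{minimize } \omega \cdot v \quad \text{subject to } Av = \alpha,\ v \in \NN^E.$$
The vector $\omega$ is \emph{generic} if each of these programs has a unique optimal solution. Call $\sigma \subseteq E$ a \emph{basis} if the corresponding columns form a basis of $\RR^V$. The \emph{$\sigma$-relaxation} of $\IP_\omega(\alpha)$ allows the entries $v_e$ with $e \in \sigma$ to be arbitrary integers.

The \emph{Gomory relaxations} are the $\sigma$-relaxations given by the maximal cells $\sigma$ of the regular triangulation induced by $\omega$. Following \cite{HT}, the programs $\IP_\omega(\alpha)$, $\alpha \in Q$, form a \emph{Gomory family} if each of them has the same optimal solution as one of its Gomory relaxations. For our graphs, this fails on a very small right-hand side.

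\begin{corollary} \label{cor.gomory}
For every generic $\omega$, there is a $0/1$ vector $\alpha \in Q$ with six nonzero entries such that, for every basis $\sigma$, the $\sigma$-relaxation of $\IP_\omega(\alpha)$ has a feasible point that costs less than the optimum of $\IP_\omega(\alpha)$. In particular, the normal matrix $A$ supports no Gomory family.
\end{corollary}

\begin{proof} The monomials $y^v$ for which $v$ is not optimal in $\IP_\omega(Av)$ span a monomial ideal $J$. This ideal is $G$-graded because $\omega$ is generic. Let $u = y^v$ and $M$ be as in Theorem \ref{thm.embedded}(1), and let $\alpha = Av$. Then $\alpha$ is the indicator vector of six vertices, and $v$ is the optimal solution of $\IP_\omega(\alpha)$.

A basis $\sigma$ covers every vertex, so it contains an edge $e$ that meets $M$. Let $\varepsilon_e \in \NN^E$ be the corresponding unit vector. Since $y_eu \in J$, there is $v' \in \NN^E$ with
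$$Av' = A(v+\varepsilon_e) \quad \text{and} \quad \omega \cdot v' < \omega \cdot (v+\varepsilon_e).$$
The point $v' - \varepsilon_e$ is feasible for the $\sigma$-relaxation, and it costs less than $v$.
\end{proof}

The \emph{edge polytope} of $G$ is the convex hull of the vectors $\rho(e)$, and these vectors are its only lattice points. A full-dimensional simplex spanned by some of them is \emph{unimodular} if its vertices form a basis of the lattice $\ZZ Q$. Ohsugi and Hibi \cite[Corollary 2.3]{OH98} proved that the edge polytope of a connected graph with normal edge ring is a union of unimodular simplices.

\begin{corollary} \label{cor.triangulation}
The edge polytope of $G$ is a union of unimodular simplices, but it has no unimodular triangulation, regular or not.
\end{corollary}

\begin{proof} The first assertion follows from Theorem \ref{thm.main}(1) and the result just quoted.

Suppose that $\Delta$ is a unimodular triangulation, regarded as a simplicial complex on $E$. Each $\alpha \in Q$ lies in the relative interior of $\cone(\sigma)$ for a unique $\sigma \in \Delta$. By unimodularity, $\alpha$ is a combination of the vectors $\rho(e)$, $e \in \sigma$, with uniquely determined positive integer coefficients. Thus exactly one factorization of $x^\alpha$ is supported on a face of $\Delta$. This says that the Stanley--Reisner ideal of $\Delta$ is $G$-graded. That ideal is radical and so has no embedded primes, contradicting Theorem \ref{thm.main}(2).
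\end{proof}

\end{document}
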